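\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bounding the Number of Faces of Stationary Polyhedra]{Bounding the Number of Faces of Stationary Polyhedra in Arbitrary Dimension and Codimension}
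\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a stationary integral $m$-varifold in $B_2\subset\R^n$ that is a finite sum of convex polytopes. We prove that the number of $m$-planes used by $V$ in $B_1$ is bounded in terms of $n$ and the mass of $V$. Nothing is assumed about the dimension, the codimension or the junctions. For $m=1$ this is Gromov's problem on the number of vertices of a geodesic net. As applications, varifold limits of stationary polyhedra are polyhedral, and the piecewise totally geodesic stationary integral varifolds of bounded volume in a round sphere have finitely many combinatorial types and finitely many volumes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Does the volume of a piecewise linear minimal variety control its combinatorial complexity? In dimension one such a variety is a geodesic net, that is, a graph with geodesic edges whose unit tangent vectors sum to zero at each vertex outside a given set of unbalanced vertices. Here the problem has two well-known forms.

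\begin{conjecture}[Gromov \cite{Gro09}, as stated in \cite{NP}]\label{c:gromov}
The number of balanced vertices of a geodesic net in the plane is bounded in terms of the number of unbalanced vertices and the total imbalance.
\end{conjecture}

\begin{question}[Becker-Kahn, see \cite{NP}]\label{q:BK}
Is the number of vertices of a closed geodesic net in a closed Riemannian manifold, for instance the round sphere, bounded in terms of its length?
\end{question}

Allard and Almgren \cite{AA} showed that a stationary integral $1$-varifold is locally a finite net, but without a uniform bound. Memarian \cite{Mem} found the sharp bounds for planar nets whose inner vertices all have degree $3$, or all have degree $4$; see also \cite{GM}. The closest earlier result is that of Bosch \cite{Bos}, who bounded the number of vertices of a net in $\R^n$ that is an almost flat $k$-sheeted cover of a line.

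We answer the question in all dimensions and codimensions. Let $1\le m<n$. A \emph{stationary polyhedron} in an open set $U\subset\R^n$ is a varifold
\[
V=\sum_F\theta_F\,|F\cap U|
\]
that is stationary in $U$, where $F$ runs over finitely many $m$-dimensional convex polytopes and the $\theta_F$ are positive integers. Since a polytope can be subdivided at will, we count planes: $N(V,A)$ is the number of affine $m$-planes spanned by those $F$ that meet the set $A$.

\begin{TheoremA}
Let $V$ be an $m$-dimensional stationary polyhedron in $B_2\subset\R^n$ with mass $\|V\|(B_2)\le\Lambda$. Then
\begin{equation}
N(V,B_1)\le C(n,\Lambda).
\end{equation}
In particular, in every cube contained in $B_1$ the varifold $V$ is carried by a simplicial complex with at most $C(n,\Lambda)$ simplices.
\end{TheoremA}

\begin{remark}
The main content of Theorem A lies in the range $2\le m\le n-2$. If $m=n-1$, then $V$ is the corner locus of a convex function whose gradient jumps by at least $1$ across each face. In higher codimension one obtains convex functions only by projecting $V$. A projection destroys integrality, and it may shrink the weight of a face by an arbitrarily large factor. Much of the proof is spent on these two difficulties.
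\end{remark}

Neither the polyhedral structure nor integrality can be dropped.

\begin{example}\label{e:sharp}
Rescalings of Scherk's singly periodic minimal surface have bounded area and unbounded topology in a fixed ball. There are also finite stationary nets in the plane, with real multiplicities at least $1$ and bounded mass in $B_2$, for which $N(V,B_1)$ is arbitrarily large. We construct them in Section \ref{s:app}. Earlier weighted nets with many vertices appear in \cite{AA}.
\end{example}

Theorem A has the following consequences. Here \emph{locally finite} means that the restriction to each relatively compact open set is a stationary polyhedron.

\begin{corollary}\label{c:compact}
\begin{enumerate}
\item[(i)] A varifold limit of locally finite stationary polyhedra is a locally finite stationary polyhedron.
\item[(ii)] A locally finite stationary polyhedron in $\R^n$ with $\|V\|(B_R)\le\Lambda R^m$ for all $R$ is contained in a union of $C(n,\Lambda)$ planes.
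\end{enumerate}
\end{corollary}

Conjecture \ref{c:gromov} is the case $m=1$, $n=2$ of (ii), as one sees by attaching rays that cancel the imbalances. The next result answers Question \ref{q:BK} for round spheres, with nets replaced by polyhedra of any dimension.

\begin{TheoremB}
Let $1\le m<n$ and $\Lambda>0$. Consider the stationary integral $m$-varifolds in $S^n$ that are finite sums of totally geodesic simplices and have volume at most $\Lambda$. Each of them can be triangulated with at most $C(n,\Lambda)$ simplices, and their volumes form a finite set.
\end{TheoremB}

We now describe the proof of Theorem A. Each projection of $V$ to $\R^{m+1}$ has a convex piecewise linear potential (Section \ref{s:pot}). Suppose that many balls contain combinatorially equivalent pieces of $V$. Convexity bounds from below the change of slope between corresponding cells. Integrality bounds it from above, because corresponding faces have tangent $m$-vectors of exactly the same length. The two bounds are incompatible unless the cells coincide (Section \ref{s:rigid}).

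Next we take a counterexample of least density, and show that it has the same shape at all scales at which planes accumulate (Section \ref{s:min}). We cover each transversal slice by annuli about a single center and deduce that it meets boundedly many planes. It follows that the faces have only countably many limit directions, so that generic projections do not degenerate (Section \ref{s:slices}). Finally we lower the dimension of the set where planes accumulate until we reach a contradiction (Section \ref{s:dim}).

Several ingredients have well-known sources. Stationary polyhedral varifolds were described as cycles with coefficients in $\Lambda_m\R^n$ by White \cite{Whi}. The correspondence between balanced hypersurfaces and convex functions is basic in tropical geometry \cite{Mik}. Our use of integrality is a localized form of the rigidity of frameworks with positive stress \cite{Con}. Coverings by annuli were used for Alexandrov spaces in \cite{LN}, and on successive level sets in \cite{Li}. The last step is a dimension reduction in the manner of Federer \cite{Fed}.

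The argument is by contradiction, and it uses the affine structure of the ambient space. It therefore leaves the following open.

\begin{question}
How fast does the best constant in Theorem A grow with $\Lambda$? Does the same bound hold for piecewise totally geodesic stationary integral $m$-varifolds, $m\ge2$, in a general closed Riemannian manifold?
\end{question}

\section{Convex Potentials and Frames}\label{s:pot}

\subsection{Stationary polyhedra}

We use the following standard facts about stationary integral varifolds \cite{All,Sim}. The mass ratio $\|V\|(B(x,r))/\omega_mr^m$ is nondecreasing in $r$, and it is constant only if $V$ is a cone with vertex $x$. A sequence with locally bounded mass subconverges to a stationary integral varifold, and the supports converge locally in the Hausdorff sense. If a vector $e$ lies in almost every tangent plane of a stationary varifold in $\R^n$, then the varifold is invariant in the direction $e$; this is the first variation formula for the fields $fe$.

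We subdivide a stationary polyhedron so that its polytopes are the $m$-faces of a polyhedral complex, and call them \emph{faces}. A plane is \emph{present at $x$} if it is spanned by a face containing $x$. Orient each face $F$ by a unit simple $m$-vector $\tau_F$. Stationarity means that the unit conormals along each $(m-1)$-face, weighted by the $\theta_F$, sum to zero. Equivalently \cite[Theorem 8]{Whi},
\begin{equation}\label{e:cycle}
\partial\sum_F\theta_F\,\tau_F\otimes[F]=0\quad\text{in }U.
\end{equation}
A complex with positive real weights that satisfies \eqref{e:cycle} is called \emph{balanced}.

\begin{lemma}\label{l:triang}
If the faces of a balanced complex in a cube span at most $K$ planes, then it is carried by a simplicial complex with at most $C(n,K)$ simplices, with constant weight on each.
\end{lemma}

\begin{proof}
If all faces around an $(m-1)$-face span the same plane $P$, then there are two of them and their weights agree. So the weight on $P$ is constant on each region cut out by the other planes. Write every plane as an intersection of hyperplanes, and triangulate the resulting arrangement in the cube.
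\end{proof}

\subsection{Potentials}

A \emph{projection} is a linear map $\pi\colon\R^n\to\R^{m+1}$ with $\pi\pi^*=\mathrm{id}$. For an $m$-vector $\tau$ define $\nu_\pi(\tau)\in\R^{m+1}$ by $\langle\nu_\pi(\tau),v\rangle=*(\pi\tau\wedge v)$. It is linear in $\tau$. If $\tau$ is a unit simple $m$-vector, then $\nu_\pi(\tau)$ is normal to the projected plane, and its length is the Jacobian of $\pi$ on that plane. For a varifold $W$, let $\pi_\bullet W$ be the push-forward under $\pi$ of the matrix-valued measure $\nu_\pi\otimes\nu_\pi\,dW$.

\begin{lemma}\label{l:pot}
Let $V$ be a stationary polyhedron in a ball $B$, and let $D\subset\R^{m+1}$ be a ball disjoint from $\pi(\overline{\spt V}\cap\partial B)$. Then there is a convex piecewise linear function $\phi^\pi$ on $D$ with $\nabla^2\phi^\pi=\pi_\bullet V$.
\end{lemma}

\begin{proof}
By \eqref{e:cycle}, the $\R^{m+1}$-valued chain $\sum\theta_F\nu_\pi(\tau_F)\otimes\pi_\#[F]$ is closed in $D$. Hence there is a piecewise constant map $\xi\colon D\to\R^{m+1}$ whose jump across $\pi F$, in the direction of $\nu_\pi(\tau_F)$, is $\theta_F\nu_\pi(\tau_F)$; contributions of overlapping faces add. Thus $\nabla\xi=\pi_\bullet V$. This is symmetric and nonnegative, so $\xi$ is the gradient of a convex function.
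\end{proof}

We call $\phi^\pi$ a \emph{potential}. Its maximal domains of linearity are convex sets of dimension $m+1$, called \emph{cells}. On a cell $c$ it equals an affine function $\ell_c$, whose gradient $\xi_c$ is the \emph{slope} of $c$. We say that $c$ \emph{meets} a set $A\subset\R^n$ if it meets $\pi A$. A common facet of two cells $c,\bar c$ is a \emph{wall}, and
\begin{equation}\label{e:jump}
\xi_c-\xi_{\bar c}=\sum\theta_F\,\nu_\pi(\tau_F).
\end{equation}
The sum is over the faces above a generic point of the wall, oriented so that $\nu_\pi(\tau_F)$ points into $c$.

\begin{lemma}\label{l:sep}
Let $c\ne c'$ be cells of $\phi^\pi$, let $B(z,r)\subset c$ and $z'\in c'$, and let $t$ be the length of $[z,z']\cap c$. If $|\nu_\pi(\tau_F)|\ge a$ whenever $\pi F$ meets $[z,z']$, then $|\xi_c-\xi_{c'}|\ge ar/t$.
\end{lemma}

\begin{proof}
After a small perturbation of $z'$, the segment ends in the interior of $c'$ and leaves $c$ through a generic point of a wall. Let $e$ be its direction and $\nu$ the outer unit normal of the wall. Then $t\langle\nu,e\rangle\ge r$. By \eqref{e:jump} and convexity, $\langle\xi_{c'}-\xi_c,e\rangle\ge a\langle\nu,e\rangle$.
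\end{proof}

\subsection{Frames}

\begin{definition}\label{d:frame}
Fix orthonormal coordinates on $\R^n$ and an integer $Q\ge1$. For each $m$-element set $I\subset\{1,\dots,n\}$, let $Z_I$ be a finite set of unit vectors in $(\R^I)^\perp$ that is not contained in a union of $Q^2$ proper linear subspaces of $(\R^I)^\perp$. The set of projections
\[
\pi_{I,\zeta}(x)=\big(x_I,\langle\zeta,x\rangle\big),\qquad \zeta\in Z_I,
\]
is a \emph{$Q$-frame}. We say that $V$ has \emph{at most $Q$ sheets} in $A$ if, for every $I$, almost every fiber of $x\mapsto x_I$ meets $A\cap\spt V$ in at most $Q$ points.
\end{definition}

Large generic sets $Z_I$ will do. By compactness, there is a constant $C$ such that, for any $Q$ points $u_a$ in one fiber, some $\zeta\in Z_I$ satisfies
\begin{equation}\label{e:zeta}
|u_a-u_b|\le C|\langle\zeta,u_a-u_b\rangle|\quad\text{for all }a,b.
\end{equation}

\begin{lemma}\label{l:list}
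A finite set $\cK$ of cells of the potentials of a frame determines a list of planes, of length bounded in terms of $|\cK|$ and the frame, with the following property. If all cells meeting some neighborhood of $x$ belong to $\cK$, then every plane present at $x$ is on the list.
\end{lemma}

\begin{proof}
Such a plane $P$ is a graph over some $\R^I$. For each $\zeta\in Z_I$, the hyperplane $\pi_{I,\zeta}P$ contains walls arbitrarily close to $\pi_{I,\zeta}x$. So it equals $\{\ell_c=\ell_{\bar c}\}$ for some $c,\bar c\in\cK$. These hyperplanes determine $P$, since $Z_I$ spans $(\R^I)^\perp$.
\end{proof}

\section{Rigidity over Frames}\label{s:rigid}

In this section $\cP$ is a finite set of projections containing a $Q$-frame, and $K\ge2$ is an integer. The stationary polyhedron $V$ has multiplicities at most $K$, and it has potentials with $|\nabla\phi^\pi|\le K$ for all $\pi\in\cP$. We consider balls $B_j=B(x_j,R_j)$, $1\le j\le J$, which lie in the domain of $V$ and project into the domains of the potentials. For a cell $c$ of $\phi^\pi$, let $r_j(c)$ be the inradius of $c\cap\pi B_j$ divided by $R_j$.

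\begin{theorem}[Rigidity]\label{t:rigid}
There are $\eta>0$ and $K_1$, depending only on $n,\cP,K$, such that the following holds for every $q$ and every $J\ge J(n,\cP,K,q)$. Suppose that for each $j$:
\begin{enumerate}
\item[(a)] $N(V,B_j)\le K$, and $V$ has at most $Q$ sheets in $B_j$;
\item[(b)] $|x-x_j|\le K|\pi(x-x_j)|$ for all $\pi\in\cP$ and all $x\in\spt V$ with $|x-x_j|\ge\eta R_j$;
\item[(c)] apart from a fixed set $\cK$ of at most $K$ cells, every cell $c$ meeting $B_j$ satisfies
\[
K|\xi_c-\xi_{c'}|\ge r_j(c),
\]
either for all cells $c'\ne c$ of the same potential that meet some $B_l$ with $l>j$, or for all those that meet some $B_l$ with $l<j$.
\end{enumerate}
Then there are $q$ indices $j$ and radii $s_j\in[\eta R_j,R_j]$ such that the balls $B(x_j,s_j)$ all meet exactly the same cells, at most $K_1$ in number.
\end{theorem}

\begin{proof}
Constants $C$ depend only on $n,\cP,K$. Put $K_1=2^K|\cP|$ and $\eta=(8K)^{-K_1-2}$.

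\subsection{Choice of radii and matching}

Fix $j$ and write $D_t=B(\pi x_j,t)$. By (b), for $t\ge\eta R_j$ the points of $\spt V$ above $D_t$ lie in $B(x_j,Kt)$. By (a), at most $K_1$ cells meet $B(x_j,R_j/K)$. So among the radii $(8K)^{-h}R_j/K$, $0\le h\le K_1$, there are two consecutive ones for which the balls meet the same cells. Call the larger one $S$ and put $s=S/4K$. Then:
\begin{itemize}
\item every cell that meets $D_S$ meets $D_{s/2}$;
\item the points of $\spt V$ above $D_S$ lie in $B_j$, and those above $D_s$ lie in $B(x_j,S/4)$.
\end{itemize}

For each $\pi$, number the cells meeting $D_S$, starting with one that contains a ball of radius $s/C$ in $D_s$. We call the places in these lists \emph{slots}, and write $\xi^j_c$ for the slope in slot $c$. Number and orient the planes counted by $N(V,B_j)$, and let $\tau^j_a$ be their unit $m$-vectors. The \emph{type} of $j$ records the lengths of all these lists and all valid relations
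\begin{equation}\label{e:rel}
\xi^j_c-\xi^j_{\bar c}=\sum_a\theta_a\,\nu_\pi(\tau^j_a),\qquad\theta_a\in\mathbb Z,\quad|\theta_a|\le K.
\end{equation}
There are at most $C$ types.

By Ramsey's theorem we may pass to a set of indices, as large as we please, that all have the same type and on which each slot is either \emph{fixed} (the cell is always the same) or \emph{moving} (the cells are pairwise distinct). We may also arrange that no cell of $\cK$ occupies a moving slot, and that each moving slot satisfies the same alternative of (c) for all $j$. Then for a moving slot $c$,
\begin{equation}\label{e:lower}
K|\xi^j_c-\xi^l_c|\ge\min\{r_j(c),r_l(c)\}\qquad(j\ne l).
\end{equation}
The first slot of each list has $r_j(c)\ge1/C$, and the slopes are bounded. So these slots are fixed if there are enough indices. We show that in fact no slot is moving, which proves the theorem with $s_j=S$.

Fix two indices $j,l$, and put $\delta\xi_c=\xi^l_c-\xi^j_c$ and $\delta\tau_a=\tau^l_a-\tau^j_a$. We regard $\delta\xi$ as a function on the discs $D_S$ of the index $j$, and $\tau=\tau^j$ and $\delta\tau$ as functions on $B_j\cap\spt V$. Across a wall in $D_S$, the identity \eqref{e:jump} is a relation of the form \eqref{e:rel}. Hence it remains true with $\delta\xi,\delta\tau$ in place of $\xi,\tau$. Choose a function $0\le\chi\le1$ that equals $1$ on $B(x_j,S/4)$, is supported in $B(x_j,S/2)$, and has $|\nabla\chi|\le C/S$. Put
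\[
\mathcal E=\int\chi\,|\delta\tau|^2\,d\|V\|.
\]

\subsection{Upper bound of the energy}

Both $\tau$ and $\tau+\delta\tau$ have length $1$, so
\begin{equation}\label{e:unit}
\mathcal E=-2\sum_I\int\chi\,\tau_I\,\delta\tau_I\,d\|V\|.
\end{equation}
Fix $I$, and take $x_j$ as the origin. By the area formula, the $I$-th integral equals
\[
\int_{\R^I}\ \sum_u\operatorname{sgn}(\tau_I)\,\theta\,\delta\tau_I\,\chi(u)\ dy,
\]
where $u$ runs over the points of $B_j\cap\spt V$ above $y$. Only $|y|<S/2$ contributes.

For a generic such $y$, choose $\zeta\in Z_I$ satisfying \eqref{e:zeta} for these points, and let $\pi=\pi_{I,\zeta}$. The segment $\{y\}\times(-\frac34S,\frac34S)$ lies in $D_S$. It crosses walls at heights $t_1<\dots<t_p$, each below a single point $u_a$, and the $u_a$ include all points above $y$ at which $\chi\ne0$. Put $t_0=-\frac34S$ and $t_{p+1}=\frac34S$, and let $g_a$ be the last component of $\delta\xi$ between $t_a$ and $t_{a+1}$. The last component of $\nu_\pi(\tau)$ is $\tau_I$. Hence the integrand above is
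\[
\sum_{a=1}^p(g_a-g_{a-1})\,\chi(u_a)=\sum_{a=0}^pg_a\big(\chi(u_a)-\chi(u_{a+1})\big),
\]
where $\chi(u_0)$ and $\chi(u_{p+1})$ stand for $0$. We have
\[
|\chi(u_a)-\chi(u_{a+1})|\le C(t_{a+1}-t_a)/S.
\]
For $0<a<p$ this follows from \eqref{e:zeta}. At the two ends it holds because $\chi(u_a)\ne0$ implies $|t_a|<S/2$. So the integrand is at most $C/S$ times the integral of $|\delta\xi|$ over the segment. Integrating in $y$ and summing over $I$ and $\zeta$, we obtain
\begin{equation}\label{e:cacc}
\mathcal E\le\frac CS\sum_c|c\cap D_S|\,|\delta\xi_c|,
\end{equation}
where the sum is over all slots.

\subsection{Lower bound of the energy}

Let $\rho_c$ be the inradius of $c\cap D_S$, and put $A_c=|c\cap D_S|/\rho_c$. We claim that
\begin{equation}\label{e:poinc}
A_c|\delta\xi_c|^2\le C\mathcal E\quad\text{for every slot }c.
\end{equation}

The boundary of a convex body has area at least its volume divided by its inradius. Since $c$ meets $D_{s/2}$, the body $c\cap D_s$ contains a homothetic copy of $c\cap D_S$ with ratio $1/C$. So its boundary has area at least $A_c/C$. Let $c_0$ be the first cell of the same potential, and let $B'\subset c_0\cap D_s$ be a ball of radius $s/C$. From every point of $D_s$ this ball subtends a cone of definite aperture. Integrating over the boundary of $c\cap D_s$, we see that the lines meeting both $c\cap D_s$ and $B'$ have invariant measure at least $A_c/C$.

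Let $G$ be the union of the cells that can be reached from $c$ by crossing walls whose area in $D_s$ is at least $\epsilon A_c$. The boundary of $G$ in $D_s$ has area at most $K_1^2\epsilon A_c$. If $c_0$ is not among these cells, then each of the above lines meets this boundary. For $\epsilon=1/C$ small, this contradicts Crofton's formula. So $c$ is joined to $c_0$ through at most $K_1$ walls of area at least $A_c/C$.

At almost every point of such a wall, \eqref{e:jump} bounds the squared jump of $\delta\xi$ by $C\sum|\delta\tau|^2$, summed over the faces above the point. There $\chi=1$, and $\pi$ does not increase area. So $A_c$ times the squared jump is at most $C\mathcal E$. Since $\delta\xi_{c_0}=0$, this proves \eqref{e:poinc}.

\subsection{Counting the indices}

We have $\delta\xi_c=0$ in the fixed slots. So \eqref{e:cacc}, \eqref{e:poinc} and the Cauchy--Schwarz inequality give
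\[
\sum_cA_c|\delta\xi_c|^2\le C\sum_{c\text{ moving}}A_c(\rho_c/S)^2 .
\]
Suppose that there are moving slots, and let $c(j)$ be the one with the largest term on the right. It does not depend on $l$, and
\[
|\xi^l_{c(j)}-\xi^j_{c(j)}|\le C\rho_{c(j)}/S\le C\,r_j(c(j))\quad\text{for all }l.
\]
Pass to at least a fraction $1/K_1$ of the indices, on which $c(j)=c$ is constant. Let $\Delta>0$ be the diameter of the set of slopes $\xi^j_c$. Then $r_j(c)\ge\Delta/C$ for every $j$. By \eqref{e:lower}, these slopes are $\Delta/C$-separated. So there are at most $C$ of them, which is false for large $J$.
\end{proof}

\begin{corollary}[Nested balls]\label{c:nested}
There are $\eta>0$ and $J_0$, depending only on $n,\cP,K$, with the following property. Suppose that (a) and (b) hold, that $B_l\subset B(x_j,KR_j)$ for $l>j$, and that $K|\nu_\pi(\tau_F)|\ge1$ whenever $\pi\in\cP$ and $\pi F$ meets the convex hull of $\bigcup_j\pi B_j$. If there are pairwise distinct planes $P_j$ present at $x_j$, or pairwise distinct cells $c_j$ meeting $B(x_j,\eta R_j)$, then $J\le J_0$.
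\end{corollary}

\begin{proof}
By Lemma \ref{l:sep}, (c) holds with $2K^2$ in place of $K$. Apply Theorem \ref{t:rigid} with $q$ larger than $K_1$ and than the bound of Lemma \ref{l:list} for $K_1$ cells.
\end{proof}

\section{A Counterexample of Least Density}\label{s:min}

From here to the end of Section \ref{s:dim}, we assume that Theorem A fails for some $m,n,\Lambda$.

\subsection{Sequences and windows}

To avoid passing to subsequences, we fix a nonprincipal ultrafilter on $\mathbb N$ and take all limits along it. Statements about the $i$-th term of a sequence are meant for almost all $i$. In particular, a sequence of nonnegative numbers is either bounded or tends to infinity. A point, a plane or a cell now means a sequence of such objects, and two sequences are identified if they agree for almost all $i$. The limit of a sequence of sets is the set of limits of their points. We often \emph{diagonalize}: if a statement with an integer parameter $j$ holds for almost all $i$, for each of infinitely many $j$, then it holds for some $j=j_i\to\infty$.

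Consider sequences of stationary polyhedra $V_i$ in balls $B_{R_i}$, with $R_i\to\infty$ and with $\|V_i\|(B_{R_i})/R_i^m$ bounded. The \emph{accumulation set} of such a sequence is
\[
\Sigma=\{x\colon N(V_i,B(x,r))\to\infty\text{ for every }r>0\}.
\]
It is closed, and $N(V_i,A)$ is bounded for every compact set $A$ disjoint from it. By our assumption and a slow dilation, there are sequences with $0\in\Sigma$. Let $\theta_*$ be the infimum, over these sequences, of the density of the limit varifold at $0$.

For each $j$, choose such a sequence with density below $\theta_*+1/j$, then a small ball, and then a suitable term. After rescaling, this gives a stationary polyhedron in $B_j$ with mass ratio below $\theta_*+1/j$ and with at least $j$ planes in $B_{1/j}$. We fix the sequence so obtained and call it $(V_i)$. Its limit $\mathbf C$ has mass ratios at most $\theta_*$ and density at least $\theta_*$ at $0$, so it is a cone. Put
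\[
Y=\spt\mathbf C,\qquad L_0=\{e\colon Y+\R e=Y\}.
\]
Letting $R_i$ grow more slowly, we may assume that the multiplicities are bounded and that $\dist(\cdot,Y)\to0$ uniformly on $\spt V_i$.

\begin{definition}
A \emph{window} is a sequence of balls $w=(B(x_i,r_i))$ with $|x_i|+r_i$ bounded. It is \emph{small} if $|x_i|+r_i\to0$. To work \emph{in $w$} is to use the coordinates $(x-x_i)/r_i$, and the corresponding coordinates on the target of each projection. We write $\Sigma^w$ for the accumulation set in $w$, and call $w$ \emph{active} if $0\in\Sigma^w$. We write $w'\le w$ if $|x_i'-x_i|+r_i'=O(r_i)$, and $w'\ll w$ if this quantity is $o(r_i)$.
\end{definition}

A window that is concentric with an active window, and at least a fixed fraction of its size, is active. If $y\in\Sigma^w$, then shrinking $w$ about $y$ slowly enough gives an active window $w'\ll w$; we call this \emph{zooming in} at $y$. In any window the limit varifold has mass ratios at most $\theta_*$. By the definition of $\theta_*$, it is therefore a cone of density $\theta_*$ about every point of $\Sigma^w$.

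Call a projection \emph{proper} if $\ker\pi\cap Y=\{0\}$. Almost every projection is proper, because $\cH^{m+1}(Y)=0$. For proper $\pi$, Lemma \ref{l:pot} gives potentials $\phi_i^\pi$ on balls exhausting $\R^{m+1}$. Their Hessians converge to $\pi_\bullet\mathbf C$. So, after adding affine functions, they converge locally uniformly to a convex function with this Hessian. Since $\mathbf C$ is a cone, the limit differs from its own blow-up at $0$ by an affine function, and we may take it to be the support function $h_\pi$ of a compact convex set $E_\pi$. On bounded sets,
\begin{equation}\label{e:grad}
\dist(\nabla\phi_i^\pi,E_\pi)\to0\quad\text{uniformly.}
\end{equation}

\subsection{The cone does not depend on the window}

\begin{lemma}\label{l:cone}
\begin{enumerate}
\item[(i)] In every active window $w$ the limit of $\spt V_i$ is $Y$, and $\Sigma^w\subset L_0$.
\item[(ii)] The limit direction of any face that meets a bounded set contains $L_0$. Hence the limit varifold in any window is invariant under $L_0$.
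\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathbf C'$ be the limit in $w$, and let $\pi$ be proper for both cones. Define $h'_\pi$ and $E'_\pi$ from $\mathbf C'$. In $w$ the potentials $\phi_i^\pi$, rescaled so as to preserve slopes, converge to a convex function whose gradients lie in $E_\pi$, by \eqref{e:grad}. Near $0$ its Hessian is at least $\pi_\bullet\mathbf C'$, so it is the sum of $h'_\pi$ and a convex function. Taking subdifferentials at $0$, we see that $E_\pi$ contains a translate of $E'_\pi$.

Now
\[
\int_{S^m}h_\pi=\Delta h_\pi(B_1)=\int_{\{|\pi x|<1\}}|\nu_\pi(\tau)|^2\,d\mathbf C(x,\tau).
\]
For a cone, $x$ lies in the plane $\tau$ almost everywhere. By rotation invariance, the average over $\pi$ of $|\nu_\pi(\tau)|^2\mathbf 1_{\{|\pi x|<1\}}$ is then a function of $|x|$ alone, and it is $O(|x|^{-m-1})$. So the average of $\int_{S^m}h_\pi$ is $c(m,n)\theta_*$, and the same holds for $h'_\pi$. Hence $E'_\pi$ is a translate of $E_\pi$ for almost every $\pi$. That is, $\pi_\bullet\mathbf C'=\pi_\bullet\mathbf C$.

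For a fixed pair $(x,\tau)$ with $x\notin Y$, almost every $\pi$ satisfies $\pi x\notin\pi Y$ and $\nu_\pi(\tau)\ne0$. Since $\pi_\bullet\mathbf C$ is carried by $\pi Y$, Fubini's theorem gives $\spt\mathbf C'\subset Y$. The reverse inclusion follows in the same way. Finally, if $y\in\Sigma^w$, then $\mathbf C'$ is a cone about both $0$ and $y$, so $y\in L_0$.

(ii) Let $e\in L_0$. Then $\tau\wedge e=0$ almost everywhere on $\mathbf C$, so $\nabla^2h_\pi\,\pi e=0$ and $\langle\cdot,\pi e\rangle$ is constant on $E_\pi$. The terms of \eqref{e:jump} all point the same way. Together with \eqref{e:grad}, this shows that $\pi(\tau_F\wedge e)\to0$ for faces $F$ meeting a bounded set. This holds for all proper $\pi$, so $\tau_F\wedge e\to0$.
\end{proof}

Let $w=(B(x_i,r_i))$ be active, let $y\in L_0$, and put $y_i=x_i+r_iy$. Applying (i) to $w$ and to larger concentric windows, we obtain for every $\eta>0$
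\begin{equation}\label{e:dirs}
\lim\frac{x-y_i}{|x-y_i|}\in Y\qquad\text{whenever }x\in\spt V_i,\quad|x-y_i|\ge\eta r_i .
\end{equation}
So condition (b) holds at $y_i$ for any finite set of proper projections, with $K$ independent of $\eta$, $w$ and $y$.

\subsection{Limit directions}

A face whose volume tends to zero leaves no trace in the limit varifold. Its direction is nevertheless restricted.

\begin{lemma}\label{l:count}
Let $d\ge1$, and let $\mathcal A$ be a countable set of $d$-dimensional directions in a Euclidean space. Consider sequences of weighted simplicial $d$-complexes in a cube, balanced in its interior, such that:
\begin{enumerate}
\item[(i)] the number of simplices is bounded, and the weights converge to positive integers;
\item[(ii)] the $d$-simplices whose volume does not tend to $0$ have limit directions in $\mathcal A$.
\end{enumerate}
Then the limit directions of all $d$-simplices whose limits meet the open cube belong to a countable set that depends only on $\mathcal A$.
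\end{lemma}

\begin{proof}
To a sequence with one such simplex marked we attach the following data: the abstract oriented complex, the marked simplex, the simplices lying in the boundary of the cube, the limit weights $\theta_F$, the simplices whose volume tends to $0$, and the oriented limit directions of the others. There are countably many possible data. So it suffices to show that they determine the limit direction of the marked simplex.

Take two sequences with the same data, and with limit unit $d$-vectors $\tau_F$ and $\tau_F'$. The coefficients $\delta_F=\theta_F(\tau'_F-\tau_F)$ define a cycle modulo the boundary of the cube. We realize it on the first sequence. The simplices with $\delta_F\ne0$ converge to convex polytopes of dimension less than $d$. We show that none of these meets the open cube.

Otherwise, among those that do, take one of largest dimension $k<d$, and a generic point $y$ of it in the open cube. Every such polytope through $y$ spans the same $k$-plane $A$ and has $y$ in its relative interior. Let $\alpha$ be a unit $k$-vector of $A$. Slice the $i$-th complex by a generic translate of $A^\perp$ at distance $o(1)$ from $y$. A simplex $F$ with $\delta_F\neq0$ whose limit contains $y$ is cut in a polytope of dimension $d-k\ge1$ and volume $v_{F,i}>0$, which shrinks to $y$. Its unit $(d-k)$-vector $u_{F,i}$ satisfies $\alpha\wedge u_{F,i}\to\tau_F$. The other simplices with $\delta_F\ne0$ stay away from $y$. So these polytopes, with coefficients $\delta_F$, form a compact cycle. Constant forms integrate to zero over it, and hence
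\[
\sum_Fv_{F,i}\,\langle\alpha\wedge u_{F,i},\delta_F\rangle=0 .
\]
But each scalar product tends to $-\frac12\theta_F|\tau'_F-\tau_F|^2<0$, a contradiction.
\end{proof}

A set of locally finite $\cH^d$-measure contains $d$-simplices in only countably many directions. In an active window, a small cube about a point outside $L_0$ meets boundedly many planes. So Lemmas \ref{l:triang}, \ref{l:cone} and \ref{l:count} give the following.

\begin{corollary}\label{c:D1}
There is a countable set $\cD_1$ that contains the limit direction of every face whose limit, in some active window, is not contained in $L_0$.
\end{corollary}

\section{Annulus Covering of Slices}\label{s:slices}

Call a pair $(w,L)$ \emph{admissible} if $L$ is a linear subspace of $L_0$ and, for every window $w'\le w$, the set $\Sigma^{w'}$ is contained in a translate of $L$. By Lemma \ref{l:cone}, every pair $(w,L_0)$ is admissible.

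\begin{theorem}[Slices]\label{t:slices}
Let $(w,L)$ be admissible, with either $L=L_0$ or $w$ small. Let $T$ be a linear complement of $L$. Then there are $\kappa>0$ and $K$ such that the following holds in $w$ for almost all $i$. Every translate $\Pi$ of $T$ contains a point $z$ for which the set
\[
\Gamma=\bigcup_{x\in\Pi\cap\bar B_1}B(x,\kappa|x-z|)
\]
satisfies $N(V_i,\Gamma)\le K$.
\end{theorem}

We first prove this for $L=L_0$. That case is used to construct frames, which then give the general case.

\subsection{The covering}\label{ss:cover}

Choose $\kappa<1/10$ so that unit vectors of $T$ have distance more than $10\kappa$ from $L$. There is a $K'$ such that, for all $\Pi$ and all $x,z\in\Pi\cap\bar B_1$, one of the two balls of radius $2\kappa|x-z|$ about $x$ and $z$ has $N\le K'$. Otherwise, the worst pair for each $i$ would give a window $B(z,|x-z|)$ whose accumulation set meets the closures of both balls. This contradicts admissibility.

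We may assume that $\Pi$ meets $\bar B_1$. Let $\rho(x)\in[0,1]$ be the largest radius with $N(V_i,B(x,\rho(x)))\le K'$. It is a $1$-Lipschitz function, and we let $z$ minimize it on $\Pi\cap\bar B_1$. Then $\rho(x)\ge2\kappa|x-z|$ on $\Pi\cap\bar B_1$. Indeed, this follows from minimality if $2\kappa|x-z|\le\rho(z)$, and from the choice of $K'$ otherwise. Consequently
\begin{equation}\label{e:whitney}
N\big(V_i,B(x,\tfrac12\kappa|x-z|)\big)\le K'\qquad\text{for all }x\in\Gamma.
\end{equation}
In particular, $N$ is uniformly bounded on the part of $\Gamma$ in each dyadic annulus about $z$.

For each $i$, take the translate $\Pi$ with the largest $N(V_i,\Gamma)$. If the theorem fails, then $\Gamma$ contains unboundedly many points at which pairwise distinct planes are present.

\subsection{The case $L=L_0$}

By compactness of the sphere and diagonalization, we can keep unboundedly many of these points so that their directions from $z$ converge uniformly to a unit vector $u$. By the choice of $\kappa$, we have $u\notin L_0$. Given $J$, let $x_1,\dots,x_J$ be the $J$ farthest from $z$, in decreasing order of distance. Each dyadic annulus contains boundedly many of our points, so the windows $w_j=B(z,|x_j-z|)$ are active. Hence $u\in Y$. By Lemma \ref{l:triang}, the set $Y$ is a finite union of convex polytopes near $u$.

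Almost every projection $\pi$ is proper and has the following properties:
\begin{itemize}
\item $|y-u|\le C_\pi|\pi(y-u)|$ for all $y\in Y$;
\item $\nu_\pi(\tau)\ne0$ for all $\tau\in\cD_1$.
\end{itemize}
For the first, note that a generic translate of $\ker\pi$ through $u$ meets $Y$ only at $u$, and that $Y$ is conical near $u$ and at infinity. Fix a $K'$-frame of such projections. For each of them $\pi u\notin\pi L_0$, because $u+L_0\subset Y\setminus\{0\}$. Choose a closed convex cone about $\pi u$, of small aperture, that meets $\pi L_0$ only at $0$. Then choose $\kappa'\le\kappa/2$ so small that the balls $B_j=B(x_j,\kappa'|x_j-z|)$ project into these cones, placed with apex at $\pi z$. None of these choices depends on $J$.

We check the hypotheses of Corollary \ref{c:nested}. The balls are nested, and (a) follows from \eqref{e:whitney}. For (b), let $x\in\spt V_i$ with $|x-x_j|\ge\eta R_j$. In $w_j$, either $x$ converges to a point of $Y\setminus\{u\}$, or it diverges and its direction converges to a point of $Y$ by \eqref{e:dirs}. In both cases (b) holds, with a constant independent of $\eta$ and $J$.

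Now let $x$ be a point of a face $F$, with $\pi x$ in the convex hull of $\bigcup\pi B_j$. Then $|x-z|\ge|x_J-z|/C$, so the window $B(z,|x-z|)$ is active. In it, $x$ converges to a unit vector $y\in Y$ such that $\pi y\ne0$ lies in our cone. So $y\notin L_0$, and $F$ has limit direction in $\cD_1$. The same reasoning applies to every face that has a point above the cone at distance at least $|x_{J_i}-z|/C$ from $z$ and within a fixed bounded set, provided that $J_i\to\infty$ slowly enough for $w_{J_i}$ to be active. Apply it to the face that minimizes $|\nu_\pi(\tau_F)|$ among these. We obtain a positive lower bound for $|\nu_\pi(\tau_F)|$ that is independent of $J$.

Corollary \ref{c:nested} now bounds $J$, a contradiction.

\subsection{Choice of frames}

\begin{lemma}\label{l:frames}
There are $a>0$ and a finite family of frames, consisting of proper projections, with the following properties.
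\begin{enumerate}
\item[(i)] Each of them is a $Q$-frame for some $Q$ such that $V_i$ has at most $Q$ sheets in $B_1$.
\item[(ii)] $|\nu_\pi(\tau_F)|\ge a$ for all of their projections $\pi$ and all faces $F$ meeting $B_1$.
\item[(iii)] For every sequence $x_i\to0$, one of the frames satisfies $|\pi(x-x_i)|\ge a|x-x_i|$ for all of its projections and all $x\in\spt V_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the set $\cD$ of limit directions of faces meeting $B_1$ is countable. Let $d=m-\dim L_0$. If $d=0$, then $\cD=\{L_0\}$ by Lemma \ref{l:cone}(ii). If $d\ge1$, slice $V_i$ by a generic translate of $L_0^\perp$ that meets the given face in $B_1$. By \eqref{e:cycle}, the slice is a balanced $d$-complex. Its weights are the $\theta_F$ multiplied by the Jacobian of the orthogonal projection of $F$ to $L_0$, which tends to $1$ by Lemma \ref{l:cone}(ii). By the case $L=L_0$ of Theorem \ref{t:slices}, the slice uses boundedly many planes in any fixed cube. Its simplices converge into a translate of $Y\cap L_0^\perp$, which has locally finite $\cH^d$-measure. Lemmas \ref{l:triang} and \ref{l:count} leave countably many limit directions for the sliced face. The limit direction of the face itself is obtained by adding $L_0$.

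Next let $x_i\to0$. Apply Theorem \ref{t:slices} to the window $B_1$ and the slice $\Pi=x_i+L_0^\perp$, obtaining $z_i$, $\Gamma$ and a bound $K$ that is independent of $(x_i)$. For each plane $P$ counted by $N(V_i,\Gamma)$, take the limit of the linear span of $P-x_i$. Take also the span of $L_0$ and the limit direction of $z_i-x_i$. These are at most $K+1$ subspaces $W_b$, of dimension at most $m+1$, and each contains $L_0$. We claim that
\begin{equation}\label{e:W}
v:=\lim\frac{x-x_i}{|x-x_i|}\in Y\cup\bigcup_bW_b\qquad\text{for all }x\in\spt V_i\setminus\{x_i\}.
\end{equation}
If $|x-x_i|\not\to0$, then $v\in Y$. Otherwise, work in the window $B(x_i,|x-x_i|)$. The limit of $\spt V_i$ there is invariant under $L_0$. So some points $x'\in\spt V_i$ converge to the component $v^\perp$ of $v$ in $L_0^\perp$. Either $z_i$ also converges to $v^\perp$, or $x'\in\Gamma$. In both cases $v^\perp$, and hence $v$, lies in some $W_b$.

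Now consider any $K+1$ subspaces of dimension $m+1$. Choose generic coordinates, so that each $(\R^I)^\perp$ lies in a complement of $L_0$. By the case $L=L_0$ of Theorem \ref{t:slices}, the number of sheets of $V_i$ in $B_1$ is then at most some $Q$. Choose generic sets $Z_I$ that form a $Q$-frame. By Fubini's theorem we may assume that its projections are proper, are injective on the given subspaces, and have $\nu_\pi\ne0$ on $\cD$. Injectivity holds with a uniform constant for all nearby tuples of subspaces. By compactness of the Grassmannian, finitely many such frames serve all tuples. Now (iii) follows from \eqref{e:W}, and (ii) follows by considering the face that minimizes $|\nu_\pi(\tau_F)|$.
\end{proof}

We fix these frames, and write $\cP$ for the set of all their projections. From now on, all cells belong to the potentials $\phi_i^\pi$ with $\pi\in\cP$.

\subsection{The general case}

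Let $w$ be small, and suppose that Theorem \ref{t:slices} fails. By Section \ref{ss:cover}, for every $J$ there are points $x_1,\dots,x_J\in\Gamma$, in decreasing order of distance from $z$, at which distinct planes are present. We may assume that the same frame satisfies Lemma \ref{l:frames}(iii) for all of them. By \eqref{e:whitney} and Lemma \ref{l:frames}, the balls $B(x_j,\frac12\kappa|x_j-z|)$ satisfy the hypotheses of Corollary \ref{c:nested} with constants independent of $J$. This contradiction proves Theorem \ref{t:slices}. \qed

\medskip

Given $L$, call a cell of $\phi_i^\pi$ \emph{long} in a window if its limit there is nonempty and invariant under $\pi L$.

\begin{corollary}\label{c:long}
Let $(w,L)$ be admissible, with $w$ small and active. Suppose that $w\gg w_1\ge w_2\ge\dots\ge w_J$, and that $c_1,\dots,c_J$ are distinct cells with $c_j$ long in $w_j$. Then $J$ is bounded in terms of $(w,L)$.
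\end{corollary}

\begin{proof}
We may assume that the cells belong to one projection $\pi$. It is injective on $L\subset Y$. Let $T'$ be a complement of $\pi L$; then $T=\pi^{-1}T'$ is a complement of $L$. The cells are convex and long. So a generic translate $\Pi'$ of $T'$ through the projection of $w_J$ meets the interior of every $c_j$, at points that converge to $0$ in $w$. By \eqref{e:dirs}, the points of $\spt V_i$ above a fixed small disc about $0$ lie in the unit ball of $w$. By Theorem \ref{t:slices}, in that disc the walls meet $\Pi'$ only within $K$ hyperplanes and possibly at the point $\pi z$. Hence $J\le2^{K+1}$.
\end{proof}

\section{Dimension Reduction}\label{s:dim}

Among the admissible pairs $(w,L)$ with $w$ small and active, choose one for which $k=\dim L$ is least. If $k=0$, then Theorem \ref{t:slices} with $T=\R^n$ bounds $N(V_i,B_1)$ in $w$, which is impossible. So $k\ge1$. We show that planes must accumulate along all of $L$ in many windows, and then that they cannot.

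\subsection{Porous accumulation sets}

\begin{lemma}\label{l:full}
For every active window $w'\le w$, there is a window $w''\ll w'$ with $\Sigma^{w''}=L$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $K$ and $\lambda>0$ such that, in every window $w''\ll w'$, some $y\in L\cap B_1$ satisfies
\begin{equation}\label{e:regular}
N(V_i,B(y,\lambda))\le K.
\end{equation}
For otherwise, diagonalizing would give a window $\le w'$ whose accumulation set contains $L\cap B_1$, and zooming in at $0$ would give $w''$. By translating the window, we see that every unit ball of $L$ contains a point satisfying \eqref{e:regular}. Fix $R=R(n)$ large, and call such points of $L\cap B_R$ \emph{regular}. In every window $\ll w'$ there is then a $k$-simplex with regular vertices that contains $0$.

\smallskip
\emph{Step 1. There are an active window $w_1\le w'$ and a finite set $\cK$ of cells with the following property. In every active window $w_2\ll w_1$, each cell whose limit meets a regular point belongs to $\cK$.}

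Otherwise we obtain arbitrarily long chains of active windows $w'\gg w^1\gg w^2\gg\cdots$, with regular points $y_j$ and distinct cells $c_j$ whose limits in $w^j$ meet $y_j$. The balls $B(y_j,\lambda)$ of the windows $w^j$ are nested. They satisfy the hypotheses of Corollary \ref{c:nested} for the whole set $\cP$, by \eqref{e:dirs}, \eqref{e:regular} and Lemma \ref{l:frames}. This is a contradiction.

\smallskip
For $\pi\in\cP$, let $\hat\phi^\pi$ be the maximum of the functions $\ell_c$ over the cells $c\in\cK$ of $\phi^\pi$. We omit the index $i$. Clearly $\hat\phi^\pi\le\phi^\pi$. In an active window $w_2\ll w_1$, only boundedly many cells meet a small ball about a regular point $y$. So, by Step 1,
\begin{equation}\label{e:agree}
\hat\phi^\pi=\phi^\pi\quad\text{on a fixed neighborhood of }\pi y.
\end{equation}
A \emph{flat} is a nonempty affine subspace on which some subfamily of these functions $\ell_c$ agree. There are finitely many flats, and they include the affine hull of every face, of any dimension, of the subdivision defined by $\hat\phi^\pi$. Call a flat \emph{transverse} if its limit direction does not contain $\pi L$.

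\smallskip
\emph{Step 2. In every active window $w_2\ll w_1$, some transverse flat has nonempty limit.}

Suppose that none has. Let $\Delta\subset L$ be a simplex that contains $0$ and has regular vertices $y_0,\dots,y_k$. We claim that there are no points $x_i$ converging to a point of $\pi\Delta$ with $\phi^\pi(x_i)>\hat\phi^\pi(x_i)$.

If there are, choose them so that the face $G_i$ of the subdivision of $\hat\phi^\pi$ that contains $x_i$ in its relative interior has least dimension. Let $x_i\to\pi y$ with $y\in\Delta$. The affine hull of $G_i$ is not transverse. So there are affine maps $\iota_i$ from $L$ to this hull with $\iota_i(y)=x_i$ and $\iota_i\to\pi|_L$. Let $\ell$ be one of the functions $\ell_c$, $c\in\cK$, that equals $\hat\phi^\pi$ on $G_i$, and let $\ell'$ be a supporting affine function of $\phi^\pi$ at $x_i$. Then $\ell'-\ell$ is positive at $x_i$. Hence it is positive at some vertex $v_i=\iota_i(y_b)$, and so on the segment $[x_i,v_i]$. By \eqref{e:agree},
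\[
\hat\phi^\pi(v_i)=\phi^\pi(v_i)\ge\ell'(v_i)>\ell(v_i),
\]
so $v_i\notin G_i$. The segment therefore meets a proper face of $G_i$ at a point $x_i'$. There $\phi^\pi\ge\ell'>\ell=\hat\phi^\pi$, and $x_i'$ converges to a point of $\pi\Delta$. This contradicts the choice of $x_i$ and proves the claim.

It follows that $\phi^\pi=\hat\phi^\pi$ on a fixed neighborhood of $0$ for every $\pi\in\cP$. So all cells near $0$ belong to $\cK$. By Lemma \ref{l:list}, $0\notin\Sigma^{w_2}$, a contradiction.

\smallskip
\emph{Step 3.} Choose an active window $w_2\ll w_1$ for which the set of transverse flats with nonempty limit is minimal under inclusion. Let $A$ be one of these flats, $\pi$ its projection, and $\vec A$ its limit direction. Let $w_3\le w_2$ and $y\in\Sigma^{w_3}$, and zoom in at $y$. By minimality, $A$ still has nonempty limit in the resulting active window. So the limit of $A$ in $w_3$ contains $\pi y$. Hence $\Sigma^{w_3}$ lies in a translate of $L'=L\cap\pi^{-1}\vec A$, which is a proper subspace of $L$. Thus $(w_2,L')$ is admissible, contrary to the choice of $k$.
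\end{proof}

\subsection{Full accumulation sets}

By Corollary \ref{c:long}, there are an active window $w_1\le w$ and a finite set $\cK$ of cells such that
\begin{equation}\label{e:known}
\text{every cell that is long in an active window $\ll w_1$ belongs to $\cK$.}
\end{equation}
Indeed, we could otherwise build chains of any length, as in Step 1 above. By Lemma \ref{l:full}, there is a window $w_2\ll w_1$ with $\Sigma^{w_2}=L$. We work in $w_2$.

Fix $y\in L$. Since $y\in\Sigma^{w_2}$, we can choose points $x_i\to y$ at which exactly one plane $P(y)$ is present, such that $P(y)$ is on none of the lists that $\cK$ determines for our frames. For an integer $K\ge1$, let $w(K)$ be the largest ball about $x_i$, of radius at most $1$, with $N\le K$. Its radius is positive and tends to $0$.

\begin{lemma}\label{l:short}
For some $K$, every cell that meets $w(K)$ and is long in it belongs to $\cK$.
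\end{lemma}

\begin{proof}
By Corollary \ref{c:long}, only finitely many cells are long in some $w(K)$. So if the lemma fails, a single cell $c\notin\cK$ meets $w(K)$ and is long in it for infinitely many $K$. Diagonalizing, we find $K_i\to\infty$ such that the limit of $c$ in $w(K_i)$ contains a translate of $\pi L$. This limit is closed and convex, so $c$ is long in $w(K_i)$. The ball of twice the radius meets unboundedly many planes. So $w(K_i)$ becomes active after a bounded translation, and this contradicts \eqref{e:known}.
\end{proof}

\begin{proof}[Proof of Theorem A]
For each $y\in L$, take $K$ as in Lemma \ref{l:short}, and a frame that satisfies Lemma \ref{l:frames}(iii) at $x_i$. Let $B(y)$ be the ball $w(K)$ shrunk by the factor $a$. Only finitely many cells of this frame meet $B(y)$. Those that are not in $\cK$ are not long.

Fix a countable dense set of unit vectors in $L$. We can choose $e$ in this set so that none of the limits in $w(K)$ of the cells just mentioned is invariant under $\R\pi e$. For each such cell $c$, one of the vectors $\pm\pi e$ is then not a recession direction of the limit. Hence there is an integer $M$ with the following property for almost all $i$. A segment in $c$ that starts in $\pi B(y)$, and makes an angle less than $1/M$ with that vector, has length at most $M$ times the radius of $B(y)$.

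There are countably many possibilities for the frame, $K$, $e$ and $M$. By Baire's theorem, they are constant on a set of points $y$ that is dense in some open subset of $L$. Given $J$, choose distinct points $y_1,\dots,y_J$ in this set such that $\pi(y_l-y_j)$ makes an angle less than $1/2M$ with $\pi e$, for all $l>j$ and all projections $\pi$ of the frame.

The balls $B(y_j)$ satisfy conditions (a) and (b) of Theorem \ref{t:rigid}, by Lemma \ref{l:frames}. They satisfy (c), by Lemma \ref{l:sep}, Lemma \ref{l:frames}(ii) and the choice of $M$. The constants do not depend on $J$. Since the radii tend to $0$, the choice of $M$ also shows that a cell outside $\cK$ that meets $B(y_j)$ misses either all later balls or all earlier balls.

For large $J$, Theorem \ref{t:rigid} gives three indices $j<l<h$ and smaller concentric balls that meet exactly the same cells. All of these cells must then belong to $\cK$. By Lemma \ref{l:list}, the plane $P(y_l)$ is on the list determined by $\cK$, contrary to its choice. This contradiction proves the bound on $N(V,B_1)$. The last assertion of Theorem A follows from Lemma \ref{l:triang}.
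\end{proof}

\section{Applications and Examples}\label{s:app}

\begin{proof}[Proof of Corollary \ref{c:compact}]
(i) The masses are locally bounded. So, in a small cube about any point, the polyhedra consist of boundedly many simplices with bounded integer multiplicities. Along a subsequence the vertices converge and the multiplicities are constant. The limit varifold is the sum of the nondegenerate limit simplices.

(ii) Apply Theorem A to the ball $B_{2R}$, rescaled, and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The cone over such a varifold is an $(m+1)$-dimensional stationary polyhedron in $B_2\subset\R^{n+1}$. By Theorem A, it lies in boundedly many linear subspaces. The proof of Lemma \ref{l:triang}, with hyperplanes through the origin, gives a bounded triangulation by nondegenerate spherical simplices. The multiplicities are bounded by monotonicity. So only finitely many weighted abstract complexes occur.

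Fix one of them. Consider the positions of its vertices on $S^n$ for which all simplices are nondegenerate and the weighted unit conormals sum to zero along each $(m-1)$-simplex. They form a semialgebraic set $X$. Along a $C^1$ path in $X$, the derivative of the volume of a totally geodesic simplex is the flux of the velocity through its boundary. On each $(m-1)$-simplex the velocity can be chosen to depend only on the motion of its own vertices. So the weighted fluxes cancel, and the total volume is constant along the path. A semialgebraic set has finitely many components, and any two points of a component are joined by a path that is $C^1$ outside a finite set \cite{BCR}. Hence the volume takes finitely many values on $X$.
\end{proof}

Finally, we construct the nets of Example \ref{e:sharp}. For $1\le j\le J$, let $t_j=3^{-j}$, and let $\ell_j(t)=2t_jt-t_j^2$ be the tangent line of $t^2$ at $t_j$. Put
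\[
f=\max_{j\text{ even}}\ell_j,\qquad g=\max_{j\text{ odd}}\ell_j,\qquad
\phi(t,y)=\max\{-3y,\ f(t)-y,\ g(t)+y,\ 3y\}.
\]
The corner locus $V$ of $\phi$, weighted by the length of the gradient jump, is stationary. Its mass in $B_2$ is $\Delta\phi(B_2)$, which is bounded independently of $J$ because $|\nabla\phi|\le3$.

Each corner of $f$ has the form $t=5b$ with $b=t_{j+2}$. There $f=9b^2$ and $g\ge\ell_{j+1}(5b)=21b^2$. So at such $t$,
\[
f-y<\tfrac12(-3y)+\tfrac12(g+y)\le\phi\qquad\text{for all }y.
\]
Thus no two cells coming from $f$ are adjacent, and in the same way no two coming from $g$ are adjacent. The derivative $\partial_y\phi$ therefore jumps by at least $2$ across every edge, and all multiplicities are at least $2$. On the other hand, the points $(t_j,0)\in B_1$ lie in the interiors of $J$ different cells. Hence $N(V,B_1)\to\infty$ as $J\to\infty$.

\end{document}
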